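\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thmm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}[lem]{Remark}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\F{{\mathcal F}}
\newcommand\D{{\mathcal D}}
\newcommand\T{{\mathcal T}}
\newcommand\Toom{\operatorname{Toom}}
\newcommand\diam{\operatorname{diam}}
\newcommand\Leb{\operatorname{Leb}}
\DeclareMathOperator*{\av}{av}

\begin{document}
\title[Continuous symmetry breaking in the plane]{Stable breaking of a
continuous symmetry in planar probabilistic cellular automata, with an
application to coupled map lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nearest neighbour probabilistic cellular automaton on $\ZZ^2$
that commutes with rotations of its spins and has long-range orientational
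order. Each cell carries a spin in $O(n)$ or $SO(n)$ and a label from a finite
set, and the transition density is analytic and strictly positive. The order
survives all small symmetric nearest neighbour perturbations. Thus the
Mermin--Wagner theorem fails on an open set of irreversible dynamics. We also
obtain a deterministic coupled map lattice with a continuum of phases, whose
finite versions have a unique absolutely continuous invariant measure. The
method is to let a self-simulating automaton of G\'acs's type solve a group
synchronization problem in three-dimensional space-time.
\end{abstract}
\maketitle

\section{Introduction}

In this article we construct a short range noisy dynamics in the plane which
spontaneously breaks a continuous symmetry, and which continues to do so when
it is perturbed. From it we derive a coupled map lattice (CML) with a continuum
of phases.

Let $G$ be $O(n)$ or $SO(n)$, $n\geq2$, with identity $I$, and let $|\cdot|$ be
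the Hilbert--Schmidt norm. The local state space is $M=G\times A$ with $A$
finite. A state $(s,a)$ consists of a \emph{spin} and a \emph{label}, and $G$
acts by $g(s,a)=(gs,a)$. Let $\lambda$ be the product of the Haar and uniform
probability measures. A \emph{rule} is a weakly continuous probability kernel
$K$ from $M^5$ to $M$ that commutes with $G$. On $\Lambda=\ZZ^2$, or on a
finite torus, it defines a probabilistic cellular automaton (PCA): all cells
draw their new states independently from $K$, given their own old state and
those of their four neighbours. We write $\xi(u)=(s(u),a(u))$ for the state at
$u=(x,t)$.

\begin{thmm}\label{theo:main}
Let $0<\delta<1$. There are a finite set $A$, a number $\epsilon>0$, and a rule
$K_*$ whose density with respect to $\lambda$ is strictly positive and
polynomial in the entries of the spins, such that every rule
$K\geq(1-\epsilon)K_*$ has the following property on $\ZZ^2$.
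\begin{enumerate}[a)]
\item If $G\neq SO(2)$, there is a translation invariant stationary measure
$\mu$ with $\int|s_x-I|\,d\mu\leq\delta$ for all $x$. In particular the
stationary measures $g\mu$, $g\in G$, are pairwise distinct.
\item If $G=SO(2)$, there are a homomorphism $\chi:\ZZ^3\to G$ and a
realization $(\xi(u))_{u\in\ZZ^3}$ of the PCA such that the field
$\chi(u)^{-1}\xi(u)$ is stationary in space and time, and
\[
\EE|s(u)-\chi(u)|\leq\delta\qquad\text{for all }u\in\ZZ^3 .
\]
On the unit vectors, $|\chi-I|\leq\delta$.
\end{enumerate}
\end{thmm}

The hypothesis holds for all rules whose densities are uniformly close to that
of $K_*$. In b) we may follow each update by a fixed rotation. This gives open
sets of planar systems that oscillate coherently for all time, at a frequency
as near as we like to any prescribed one.

Weakly coupled expanding maps have a unique natural invariant measure
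\cite{BS,KL}. The phase transitions of Gielis and MacKay \cite{GM}, Bardet and
Keller \cite{BK} and de Maere \cite{dM} are modelled on Toom's PCA
\cite{Toom,LMS} and have a discrete order parameter. For a lattice of
oscillators the order parameter is an angle, and the expected answer is quite
different. In equilibrium, planar order is excluded by the Mermin--Wagner
theorem \cite{MW,DS,Pf}. Out of equilibrium, Grinstein, Mukamel, Seidin and
Bennett \cite{GMSB} argued that the phase roughens like a growing interface, so
that coherence requires more than two dimensions. Rotating states do exist in
dimension three \cite{MS}.

Physicists have found exceptions in the plane, by non-rigorous calculation and
by simulation. They involve, for instance, self-propulsion \cite{TT}, a
conservation law \cite{BR} or an imposed shear \cite{NMS}. Such mechanisms can
be fragile: Maire and Kuroda \cite{MK} find that rare phase slips destroy the
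order produced by conservative noise. We know of no earlier proof of continuous
symmetry breaking for a homogeneous finite range planar dynamics with compact
spins and smooth positive transition densities. Robust memories with a
continuous symmetry are suggested as a direction of research in \cite{LR}.

In \cite{BK} a phase transition is distinguished from a bifurcation by
requiring that every finite version of the lattice has a unique, mixing,
absolutely continuous invariant measure. Our second result meets this
requirement.

\begin{thmm}\label{theo:cml}
Let $G\neq SO(2)$ and let $\mu$ be the measure of Theorem~\ref{theo:main} for
$K=K_*$. There is a translation invariant nearest neighbour CML $\T$ on
$([0,1)\times M)^\Lambda$ that commutes with $G$ and has the following
properties. Its local map has finitely many analytic branches, each uniformly
expanding in the cell's own interval coordinate, and:
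\begin{enumerate}[i)]
\item On each torus $\Lambda=(\ZZ/L\ZZ)^2$, $\T$ has a unique absolutely
continuous invariant probability measure. It is mixing, $G$-invariant and
equivalent to $(\Leb\otimes\lambda)^\Lambda$.
\item On $\ZZ^2$, all the measures $\Leb^\Lambda\otimes g\mu$, $g\in G$, are
$\T$-invariant. Their conditional distributions on finite sets of cells have
densities bounded away from $0$ and $\infty$.
\end{enumerate}
\end{thmm}

Our examples are designed for the purpose. The set $A$ is enormous, and the
coupling in Theorem~\ref{theo:cml} is discontinuous, as in \cite{GM}. The
labels carry a hierarchy of periodic patterns, which the roughening argument
does not take into account. We make no claim about the usual oscillator models.

The proof starts from \emph{group synchronization}. Abbe, Massouli\'e,
Montanari, Sly and Srivastava \cite{AMMSS} showed that elements of $G$ placed
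on $\ZZ^3$ can be approximately recovered, up to a common rotation, from noisy
observations of the ratios of neighbours; see also \cite{GS}. The space-time of
a planar system is $\ZZ^3$. However, the recovery must now be carried out
causally, by finitely many local states which are themselves subject to noise.
For this we use self-simulation, due to G\'acs \cite{G89,G01}, with addresses
protected by Toom's rule as in \cite{G89,DST} and with growing block sizes as
in \cite{G01,DRS}.

Reliable computation alone is not enough, because the observations cannot be
protected. A fault may bias an observation in a way that depends on the stored
data, and such a bias need not average out. We therefore route the observations
through a part of space-time that is free of stored data. This makes the errors
on every scale local functions of the noise, outside a small exceptional event
(Lemma~\ref{lem:local}). Symmetry then centres them.

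Section~\ref{sec:rule} defines $K_*$. Sections~\ref{sec:local}
and~\ref{sec:global} treat the faults and reduce Theorem~\ref{theo:main} to a
variance estimate, which is proved in section~\ref{sec:variance}.
Section~\ref{sec:bif} compares with finite, very noisy and one-dimensional
systems. Theorem~\ref{theo:cml} is proved in section~\ref{sec:cml}.

\section{The local rule}\label{sec:rule}

We define deterministic automata $F_0,F_1,\dots$ on $\ZZ^2$, each of which
simulates the next. Only $F_0$ is part of $K_*$. Level $k$ has the parameters
\[
m_k=m_0(k+1)^2,\qquad \ell_k=m_k^2,\qquad Q_k=m_k^3,\qquad U_k=C_0Q_k .
\]
Here $C_0$ is an absolute constant fixed below and $m_0$ is a large even
integer. Note that $Q_{k+1}\leq64Q_k$. Constants $C$ may depend on $n$, but not
on $m_0$, $k$ or $K$. We often drop the index $k$.

Points of $\ZZ^2$ are \emph{cells} and points of $\ZZ^3$ are \emph{sites}. We
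use the maximum distance, and $B(u,q)$ is the closed cube of radius $q$. Put
$w_0=0$, $w_1=(1,0)$, $w_2=(0,1)$. The \emph{predecessors} of $u=(x,t)$ are
$u^{(j)}=(x+w_j,t-1)$, and the pairs $u^{(j)}\to u$ are the \emph{edges}. The
three edge directions form a basis of $\ZZ^3$.

The level $k+1$ site $u=(X,T)$ is represented on level $k$ by the \emph{block}
$QX+[0,Q)^2$ during the \emph{period} $(U(T-1),UT]$. In coordinates relative to
$(QX,U(T-1))$, its \emph{interior} and its \emph{sample cube} are
\[
J=[10\ell,Q-10\ell]^2\qquad\text{and}\qquad D(u)=[\ell,2\ell)^3 .
\]

Let $G_k$ consist of those elements of $G$ that are products of at most $n$
reflections in integer vectors with entries bounded by $Q_k^5$. These are
rational matrices, and their number is polynomial in $k$. Every orthogonal
matrix is a product of at most $n$ reflections, so $G_k$ is $Q_k^{-4}$-dense in
$G$ for large $m_0$. Let $[Y]_k$ be the element of $G_k$ nearest to the matrix
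$Y$. Ties are always broken in a fixed order.

\subsection*{The estimator}
Each site $u$ of level $k$ receives an \emph{input}
$y(u)=(y_0,y_1,y_2)\in G_k^3$, and we attach $y_j$ to the edge $u^{(j)}\to u$.
One should think of $y_j$ as an observation of $\psi(u^{(j)})^{-1}\psi(u)$ for
some hidden $\psi:\ZZ^3\to G$.

Join sites $v,v'$ by the lattice path that adjusts the first coordinate, then
the second, then the time. Replace each step between $(x,t)$ and $(x+w_j,t)$ by
the two edges through $(x+w_j,t-1)$. Call the resulting path $\gamma(v,v')$.
Let $y_{vv'}$ be the ordered product of the inputs along it, with inverses for
edges traversed backwards. Only inputs at sites of the lattice path occur.

For a level $k+1$ site $u$, choose the \emph{root} $v_*\in D(u)$ that minimizes
\begin{equation}\label{eq:root}
\av_{v,v'\in D(u)}|y_{v_*v}\,y_{vv'}-y_{v_*v'}|^2 ,
\end{equation}
where $\av$ is the arithmetic mean. Put $f(v)=y_{v_*v}$ on $D(u)$. The intended
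input of $u$ is
\begin{equation}\label{eq:est}
\Big[\av_{v'\in D(u^{(j)}),\,v\in D(u)}f(v')\,y_{v'v}\,f(v)^{-1}\Big]_{k+1},
\qquad j=0,1,2 .
\end{equation}

\subsection*{Words and gates}
Fix a universal one-tape Turing machine with a program track and twelve binary
tracks. Regard it as a radius one cellular automaton $\Gamma$ on a finite
alphabet $\Sigma$, in which blank and halted configurations are fixed. Add one
letter that spreads to the right at unit speed.

A level $k$ \emph{word} is a string of $\beta2^k$ letters. It is read as a bit
string by treating all letters other than $1$ as $0$. The level $k$
\emph{gates} have three words as arguments. They are:
\begin{itemize}
\item all maps $\Sigma^3\to\Sigma$, applied letter by letter;
\item the middle word after $\beta2^k$ steps of $\Gamma$ on the concatenated
arguments;
\item the constant $\iota_k$, which shows the machine in its initial state at
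the left end, with a program $\Pi$ and with $k$ in unary.
\end{itemize}
The integer $\beta$ and the program $\Pi$ are chosen later. The program has
numbered \emph{tasks}, and task $0$ adds one to a unary numeral. Call an
operation on words \emph{elementary} if it is given by a circuit of gates whose
diagram does not depend on $k$, $m_0$, $\Pi$ or $\beta$.

\begin{lem}\label{lem:gates}
Suppose that on each level $k$ all tasks stop in fewer than $\beta2^k$ steps,
and that the non-blank part of $\iota_{k+1}$ fits into a level $k$ word. Then
the following are elementary:
\begin{enumerate}[a)]
\item running a given task on at most eight bit strings;
\item choosing between two words according to a bit computed by a given task;
\item computing, with level $k$ gates, the halves of the value of a level $k+1$
gate from the halves of its arguments.
\end{enumerate}
\end{lem}
\begin{proof}
For a), write the arguments and the task number on tracks of $\iota_k$, apply
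the second gate with blank outer arguments, and read off the output track. The
task number is produced by repeated use of task $0$. For b), turn the bit into
a constant word by means of the spreading letter, and select letter by letter.

Assertion c) is clear for the first kind of gate. For the second, apply the
level $k$ gate to consecutive triples among the six half-words, and then to
consecutive triples among the four results. (This is Gosper's recursion
\cite{Gos}.) The first half of $\iota_{k+1}$ is obtained from $\iota_k$ by task
$0$, and the second half is blank.
\end{proof}

\subsection*{The form of $F_k$}
A level $k$ state consists of twelve words: a \emph{record} and \emph{slots}
$0,\dots,10$. The input is given as a word too. Records and inputs are read
from prefixes whose lengths are polynomial in $k$, and invalid codes are read
as default values.

The new record is computed by a task from the input triple, the five old
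records of the neighbourhood, and the old slot $0$. Each new slot is selected,
according to an address contained in the new record, from the following list:
\begin{itemize}
\item the blank word, or an old slot of one of the five cells;
\item any gate, applied to the letterwise majorities of the old slots $1$--$3$,
$4$--$6$ and $7$--$9$;
\item the output of a task called \emph{Est}, applied to the new record.
\end{itemize}
So $F_k$ is elementary, whatever the tasks are. By Lemma~\ref{lem:gates}c), one
fixed circuit of level $k$ gates computes the $24$ half-words of a new level
$k+1$ state from $120$ old half-words and the first half of the input word. The
second half of the input word is taken to be blank.

We order the \emph{nodes} of this circuit as follows. Node $0$ holds the input,
node $1$ copies node $0$, and node $2$ copies node $1$. The rest of the circuit
takes its input from node $2$. The last $24$ nodes are the \emph{state nodes};
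they copy the outputs. Nodes $3,\dots,122$ copy the state nodes of the five
neighbouring blocks from the previous period. All other arguments are earlier
nodes of the same block.

\subsection*{The timetable}
In each block, node $0$ has one \emph{location}, the \emph{collector} $z_0$.
Every other node has three. All locations lie on the diagonal of the block, at
mutual distances at least $\ell/2$. Those of nodes $0,1,2$ lie in
$[3\ell,8\ell]^2$, and the others lie in $J$. The north-east corner $z_1$ of
$J$ is a location of the state node for the first half of the record.

At time $Q$ of each period, the collector writes the output of Est into its
slot $0$. From time $3Q$ on, the nodes $1,2,\dots$ are \emph{executed} in turn.
Each location of the node receives, in its slots $1$--$9$, the words in slot
$0$ of the three locations of each of its three arguments. (For node $1$, all
of them come from $z_0$.) These $27$ transfers take place one after another. In
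each, the word travels in slot $10$ at unit speed, first along a row and then
along a column. Finally the three locations apply the gate of the node to the
majorities and write the result into slot $0$.

Consecutive transfers and gate evaluations are separated by $Q$ idle steps. The
whole procedure takes at most $C_0Q$ steps for an absolute integer
$C_0\geq10$, which we now fix. A location keeps slot $0$ until it is rewritten,
and keeps slots $1$--$9$ from arrival until use. All other slots are set to
blank.

\subsection*{The record}
A record has three fields.

The \emph{address} should equal $(x\bmod Q,\,t\bmod U)$. Each of the three
predecessors predicts it, and the majority prediction is adopted (that of
$u^{(0)}$ if all differ). The rest of the update relies on this new address.

The \emph{log} has entries $(w,i)$, where $w\in\ZZ^2$ and
$\|w\|_1\leq i\leq3U$. Entry $(w,i)$ should equal $y(x+w,t-i)$. Entry $(0,0)$
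is the current input. If $i>\|w\|_1$, the entry is copied from the cell's old
entry $(w,i-1)$. If $i=\|w\|_1>0$, it is copied from entry $(w-w',i-1)$ of the
cell $x+w'$, where $w'$ is a fixed unit vector with $\|w-w'\|_1=i-1$. Thus an
input travels at once to its destination along a shortest route, and waits
there. At time $Q$ of a period the log of the collector covers all inputs in
\eqref{eq:est}. The task Est evaluates \eqref{eq:est} from it.

The \emph{display} $h\in G_k\cup\{\bot\}$ passes information down the
hierarchy. Outside $J$ it is $\bot$. At the \emph{refresh sites}
$u=(QX+z_1,UT+1)$ it is
\begin{equation}\label{eq:refresh}
h(u)=[\,h^+y_{v_*u}\,]_k .
\end{equation}
Here $h^+$ is the display of the level $k+1$ record in slot $0$, and $v_*$ is
the root of $D(X,T)$; both $v_*$ and $y_{v_*u}$ are computed from the log. At
all other interior sites,
\begin{equation}\label{eq:transport}
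h(u)=[\,h(u^{(j)})\,y_j(u)\,]_k ,
\end{equation}
with $j=0$ at $z_1$, $j=2$ on the rest of the east side of $J$, and $j=1$
elsewhere. In both formulas an argument $\bot$ gives the value $\bot$.

This specifies the tasks, hence $\Pi$. With exact rational arithmetic and
exhaustive search over $G_k$, $G_{k+1}$ and $D(u)$, their running times are
polynomial in $k$, and they do not depend on $\beta$. We now choose $\beta$ so
large that Lemma~\ref{lem:gates} applies, and that the codes of level $k+1$
records and inputs fit into a level $k$ word. The order of the choices is: the
circuit, $C_0$, $m_0$, $\Pi$, $\beta$. None depends on a later one.

\subsection*{The rule $K_*$}
Let $A$ be the set of level $0$ states. We first use coordinates
$(g,a)\in G\times A$ and call $g$ the \emph{frame}. Choose polynomials
$\pi(y|g)$ in the entries of $g$, indexed by $y\in G_0$, which are positive on
$G$ and satisfy
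\begin{equation}\label{eq:pi}
\sum_y\pi(y|g)=1,\qquad\sum_y\pi(y|g)\,|y-g|^2\leq5Q_0^{-8}.
\end{equation}
They are obtained by approximating a continuous partition of unity.

The rule $K_0$ draws the new frame $g(u)$ from Haar measure. It then draws
$y_j(u)$, $j=0,1,2$, independently from $\pi(\,\cdot\,|g(u^{(j)})^{-1}g(u))$,
and applies $F_0$ to the labels. Put
\[
\rho=60C_0,\qquad R=7\rho,\qquad 2\epsilon=Q_0^{-R-1},\qquad
K_*=(1-\epsilon)K_0+\epsilon\lambda .
\]
The spin is $s=g\,h(a)^{-1}$, where $h(a)$ is the display and $\bot$ is read as
$I$. The change from $(g,a)$ to $(s,a)$ preserves $\lambda$, the action of $G$
and polynomials. So $K_*$ has the form required in Theorem~\ref{theo:main}.

\section{The faults: local effects}\label{sec:local}

Fix a rule $K\geq(1-\epsilon)K_*$ and write $K=(1-2\epsilon)K_0+2\epsilon K_1$.
We drive the PCA by independent identically distributed \emph{noise}
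$\omega(u)$. It consists of a coin, a Haar element and a uniform variable. With
probability $2\epsilon$ the coin declares a \emph{fault}, and $K_1$ is sampled
by means of the uniform variable. Otherwise $g(u)$ is the Haar element, and the
uniform variable is used to sample the input. The arguments of this section are
deterministic.

A level $k+1$ configuration is \emph{encoded} on level $k$ by placing its
half-words in slot $0$ of all locations of the state nodes. Addresses are set
correctly, displays are $\bot$, and everything else has a default value. A
\emph{run of height $H$} is a trajectory whose initial labels are obtained from
a level $H$ configuration by encoding $H$ times. The initial frames are
arbitrary. A run may start at any integer level $H$ time; unless stated
otherwise it starts at $0$. It is also a run of each smaller height.

Let $\eta^0$ be the field of labels. Define $\eta^{k+1}(X,T)$ by taking
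letterwise majorities over the locations of each state node in $\eta^k$, at
time $U_kT$. Let $y^k(u)$ be entry $(0,0)$ of the log of $\eta^k(u)$, and let
$h^k(u)$ be its display.

For $Y\subset\ZZ^3$, let $\Toom(Y)$ be the smallest superset of $Y$ containing
every site that has two predecessors in it. Let $\F_0$ be a set, bounded below
in time, that contains all sites within distance $1$ of a fault. For a level
$k+1$ site $u=(X,T)$ put $N(u)=B((QX,UT),50U)$, and define
\begin{equation}\label{eq:damage}
\D_k=\Toom(\F_k),\qquad \F_{k+1}=\{u:\diam(\D_k\cap N(u))>r\}.
\end{equation}
The absolute constant $r$ is chosen in Lemma~\ref{lem:sparse}. Sites in $\D_k$
are called \emph{damaged}.

\begin{lem}\label{lem:sim}
In a run of height greater than $k$, the following hold after the start.
\begin{enumerate}[a)]
\item If $u\notin\D_k$, then $\eta^k(u)$ results from $F_k$ and has the correct
address.
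\item If $u\notin\F_{k+1}$, then $\eta^{k+1}(u)$ results from $F_{k+1}$. Its
input is the word held by a majority of the locations of node $2$ just after
their execution.
\end{enumerate}
\end{lem}
\begin{proof}
Outside $\F_k$ the field $\eta^k$ obeys $F_k$: for $k=0$ by definition, and
otherwise by b) on the previous level. A site outside $\D_k$ has at least two
undamaged predecessors, so a) follows by induction on time.

For b), let $E=\D_k\cap N(u)$, so that $\diam E\leq r$. Elsewhere in $N(u)$ the
timetable is followed. Words left by $E$ in unused slots are erased without
being used. The set $E$ meets at most one location and at most one travelling
word. A travelling word comes within distance $r$ only of locations congruent
modulo $Q$ to one of its endpoints. Hence there is a single class of locations
modulo $Q$ such that only words stored at, sent from, or sent to this class are
harmed.

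In time, $E$ overlaps at most one execution. Any other execution leaves the
three locations of its node with equal words, whatever its arguments contained.
At most one of these words is harmed later.

If $E$ overlaps the execution of a node other than node $1$, then the three
copies of each argument were equal before $E$ began. If the harmed class
belongs to the executed node, its other two locations obtain the right word. If
not, each majority vote has at most one wrong entry, and all three locations
obtain the right word. Finally, if $E$ overlaps the execution of node $1$, then
node $2$ is executed without damage and its three words agree.

Thus each node from node $2$ on has a value held by at least two of its
locations, and these values satisfy the equations of the circuit.
\end{proof}

If $T>50$ and $N(u)$ contains no damage, the relevant logs are correct. In that
case $y^{k+1}(u)$ is given by \eqref{eq:est} applied to $y^k$.

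We next define the frames $\psi^k$ that the inputs $y^k$ observe. They are used
only in the analysis. Let $\chi_k:\ZZ^3\to G$ be deterministic homomorphisms.
They are trivial unless $G=SO(2)$, in which case they are chosen in
section~\ref{sec:variance}. Put $\psi^0(u)=\chi_0(u)g(u)$. For a level $k+1$
site $u$, compute $v_*$ and $f$ from $y^k$, and put
\begin{equation}\label{eq:frames}
b(v)=\psi^k(v)f(v)^{-1},\qquad\bar b=\av_{v\in D(u)}b(v),\qquad
\psi^{k+1}(u)=\chi_{k+1}(u)\Psi(u),
\end{equation}
where $\Psi(u)$ is a point of $G$ nearest to $\bar b$. To make this choice
equivariant, we apply a fixed Borel selection to $\psi^k(v_*)^{-1}\bar b$ and
multiply the result by $\psi^k(v_*)$ on the left.

A level $k$ site $u$ is represented by a box $[u]$ of level $0$ sites. Both
$\eta^k(u)$ and $\psi^k(u)$ are functions of the states in $[u]$. We say that
two runs, or their noises, \emph{agree under $u$} if they agree on $[u]$.

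\begin{lem}[Locality]\label{lem:local}
Consider two runs of height $k$ with the same set $\F_0$. Let
$u=(X,T)\notin\F_k$. Suppose that both runs start before the level $k$ time
$T-\rho$, and that their noises agree under all sites of $B(u,\rho)$.
\begin{enumerate}[a)]
\item The runs have the same $y^k(u)$ and the same $\psi^k(u)$.
\item If also $\eta^k$ agrees at all sites of $B(u,\rho)$ with time less than
$T$, then the runs agree under $u$.
\end{enumerate}
\end{lem}
\begin{proof}
For $k=0$, neither $u$ nor its predecessors are faults, and both claims follow
from the definition of $K_0$.

Assume the lemma on level $k$, and let $u$ be a site of level $k+1$. Put
$E=\D_k\cap N(u)$. If $E\neq\emptyset$, let $(x_E,t_E)$ be one of its earliest
sites. Let $N'$ and $N''$ be the cubes concentric with $N(u)$ of radii $40U$
and $20U$. Since $\rho Q=60U$, the level $k$ statement applies at all sites of
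$N(u)\setminus E$. In particular $y^k$ and $\psi^k$ agree there.

\smallskip\noindent\emph{Step 1: before the damage.}
Let $v\in N'$ have time at most $UT$. Suppose that $B(v,5U)$ contains no damage
up to the time of $v$. Then the address and the log at $v$ are correct. Each
non-blank slot holds the value of a node from the current or the previous
period. The display is $\bot$ or descends from a refresh at most $U+2Q$ steps
earlier.

Consequently $\eta^k(v)$ is a fixed function of the inputs $y^k$ on
$N(u)\setminus E$ and of the states $\eta^{k+1}$ in $B(u,\rho)$ at times less
than $T$. The latter enter only if $v$ is interior, or carries a word sent from
an interior location. We call such sites \emph{busy}.

\smallskip\noindent\emph{Step 2: inside the damage.}
Let $r'=(r+2)(\rho+1)$. Suppose that $E$ meets $N''$ and that $\eta^k$ agrees
on $B((x_E,t_E),r')$ at times before $t_E$. We claim that the runs agree under
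all sites of $E$.

We show by induction on $i=-1,0,\dots,r$ that they agree under $(x,t_E+i)$
whenever $\|x-x_E\|_\infty\leq r'-(i+2)\rho$. This radius is at least $r+1$.
For sites outside $E$, apply b) on level $k$. Now consider together the boxes
of the sites of $E$ at time $t_E+i$. The runs agree on their lateral boundary
and on the time slice before them, and they have the same noise inside. Since
$K$ is a nearest neighbour rule, they agree inside as well.

\smallskip\noindent\emph{Step 3: proof of a).}
Call $(x,t)$ \emph{quiet} if both coordinates of $x$ lie in $[0,9\ell]$ modulo
$Q$, or if one of them does and $t\in[\ell,2Q]$ modulo $U$.

Quiet sites are at distance at least $\ell$ from busy sites. For interior sites
this is clear. A word sent from an interior location goes to an interior
location. It therefore always has a coordinate in $[10\ell,Q-10\ell]$ modulo
$Q$, and it travels only at times in $[3Q,U]$ of a period.

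The sample cubes are quiet. So are the lattice paths in \eqref{eq:root} and
\eqref{eq:est}, because they move in space at a time in $[\ell,2\ell)$, and
then move in time above $[\ell,2\ell)^2$. Their inputs reach the collector
along shortest routes. Such a route either stays in the corner square
$[0,9\ell]^2$, or stays in a quiet strip and ends before time
$Q+18\ell\leq2Q$. The collector and the executions of nodes $1$ and $2$ are
quiet too. Let $Z\subset N''$ be the set of all the quiet sites just listed.

At undamaged sites of $Z$ the relevant entries are copied or computed as
prescribed. By Lemma~\ref{lem:sim}b) and \eqref{eq:frames}, $y^{k+1}(u)$ and
$\psi^{k+1}(u)$ are therefore determined by $(y^k,\psi^k)$ on $Z\setminus E$
and by the states under $Z\cap E$. If $Z\cap E$ is empty, we are done.
Otherwise $B((x_E,t_E),r')$ contains no busy site, because $r+r'<\ell$. Step 1
then verifies the hypothesis of Step 2, and a) follows.

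\smallskip\noindent\emph{Step 4: proof of b).}
Now Step 1 gives agreement at busy sites too. We claim that $\eta^k$ agrees, up
to time $UT$, within distance $\rho$ of the block and period of $u$.

If $E$ misses $N''$ or $t_E>UT$, this follows from Step 1. Otherwise Step 1
gives agreement on $N'$ before $t_E$, and Step 2 gives agreement under $E$.
Outside $E$, both runs obey $F_k$ with the same inputs. So agreement propagates
to time $UT$, in at most $21U$ steps, losing one cell of radius per step. This
proves the claim.

Finally, b) on level $k$ gives agreement under the undamaged sites of the block
and period of $u$. The damaged ones were treated in Step 2.
\end{proof}

\section{The faults: global effects}\label{sec:global}

From now on $\F_0$ is the union of the cubes $B(v,1)$ over all faults $v$ after
some fixed time.

\begin{lem}\label{lem:sparse}
There is an absolute constant $r$ such that, for large $m_0$, we have
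$\PP(u\in\D_k)\leq Q_k^{-20}$ for all $k$ and $u$.
\end{lem}
\begin{proof}
Call a random set \emph{$\kappa$-sparse} if it is covered by a random family of
cubes of integer radii $q\geq1$ with the following property: any given pairwise
disjoint cubes, of radii $q_i$, all belong to the family with probability at
most $\prod_i\kappa(q_i)$. We call this product the \emph{weight} of the
collection. We show by induction that $\F_k$ is $Q_k^{-R-q}$-sparse. For $k=0$
this is the choice of $\epsilon$.

Twice we use the following union bound. Suppose that each cube $B$ of radius
$q$ comes with a deterministic list of collections of disjoint cubes inside
$B$, of total weight at most $\kappa'(q)$. Select $B$ if one of these
collections belongs to the old family. Then the selected cubes satisfy the
product bound with $\kappa'$. The same holds for a level $k+1$ cube $B$, with
collections inside the region that represents $B$ on level $k$.

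\smallskip\noindent\emph{From $\F_k$ to $\D_k$.}
We use Toom's contour lemma in the form of \cite[Explanation Tree
Lemma]{G95}; see also \cite[Appendix A]{LMS}. If $Y$ is finite and
$v\in\Toom(Y)$, then there is a finite set $V\ni v$, connected by steps of
length one, with $\#V\leq4\,\#(V\cap Y)$.

Each cube $B(v_i,3q_i)$ is contained in $\Toom(Y_i)$ for a set $Y_i$ of at most
$Cq_i$ sites in $B(v_i,Cq_i)$. Indeed, take the north and east sides of its
spatial square, $12q_i$ steps before the cube begins. Add the north-east corner
at all times from then until the cube ends. The two sides persist, and the
square fills up from the corner within $12q_i$ steps.

Let $v\in\D_k$. Then $v$ lies in the Toom closure of finitely many cubes of the
family. By Vitali's covering lemma there are disjoint ones among them,
$B(v_i,q_i)$, whose triples cover them all. Apply the contour lemma to
$Y=\bigcup Y_i$. Retain the indices with $Y_i\cap V\neq\emptyset$, and let
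$q\geq1$ be the sum of their radii. Then $\#V\leq Cq$, so $v$ and the retained
centres lie in a connected set of at most $Cq$ sites.

For given $v$ and $q$ there are thus at most $C^q$ possible collections. They
lie in $B(v,C_1q)$ for an absolute integer $C_1$, and their total weight is at
most $C^qQ^{-R-q}\leq Q^{-R-q/2}$. Hence $\D_k$ is $Q^{-R-cq}$-sparse with
$c=1/(2C_1)$. In particular,
\[
\PP(u\in\D_k)\leq\sum_{q\geq1}(2q+1)^3Q^{-R-cq}\leq Q^{-20}.
\]

\smallskip\noindent\emph{From $\D_k$ to $\F_{k+1}$.}
Let $r=\lceil8\rho(R+2)/c\rceil$. If $u\in\F_{k+1}$, take two damaged sites of
$N(u)$ at distance greater than $r$, and cubes of the family that cover them.

If both radii are at most $r/4$, the two cubes are disjoint. They lie in the
region representing $B(u,q')$ with $q'=\rho$, and their weight is at most
$Q^{-2R}=Q^{-\frac74(R+q')}$.

Otherwise one cube has radius $q>r/4$. It lies in the region representing
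$B(u,q')$ with $q'=\rho+\lfloor2q/Q\rfloor$. Distinguishing $q'\leq2\rho$ from
$q'>2\rho$ gives $q\geq rq'/(8\rho)$. So its weight is at most
$Q^{-R-(R+2)q'}\leq Q^{-2(R+q')}$.

At most $(CQq')^8$ collections arise for a given $B(u,q')$. For large $m_0$
their total weight is at most $Q^{-\frac32(R+q')}\leq Q_{k+1}^{-R-q'}$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{theo:main}.}
Fix a large $H$. Consider a run of height $H+1$ with independent Haar initial
frames, started from a level $H+1$ configuration whose displays all equal $I$.
The \emph{error} of a level $k$ edge $e=(u^{(j)}\to u)$ is
\[
\zeta_e=\psi^k(u^{(j)})\,y_j^k(u)\,\psi^k(u)^{-1}.
\]
Likewise put $\zeta_{vv'}=\psi^k(v)\,y^k_{vv'}\,\psi^k(v')^{-1}$. This is the
ordered product of the $\zeta_e^{\pm1}$ along $\gamma(v,v')$. Call an edge
\emph{late} if both its times exceed $\rho$. In the next section we choose the
$\chi_k$, with $|\chi_k-I|\leq CQ_k^{-3}$ on unit vectors, so that
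\begin{equation}\label{eq:variance}
\|\zeta_e-I\|_2:=(\EE|\zeta_e-I|^2)^{1/2}\leq Q_k^{-3}
\quad\text{for all late edges of level }k\leq H .
\end{equation}
We take this for granted here.

Put $\theta^k=\psi^k(h^k)^{-1}$ where $h^k\neq\bot$, and $\theta^k=0$
elsewhere. Start at an interior level $k$ site $u$ and follow the predecessors
used in \eqref{eq:transport}. Within $U+2Q$ steps we reach a refresh site
$\hat u=(QX+z_1,UT+1)$. Call $u^+=(X,T)$ the \emph{parent} of $u$. We claim
that for $k<H$ and $T\geq2$,
\begin{equation}\label{eq:down}
\EE\big|\chi_{k+1}(u^+)\theta^k(u)-\theta^{k+1}(u^+)\big|\leq C/Q_k .
\end{equation}

By Lemma~\ref{lem:sparse} we may ignore the event that $B(u,5U)$ contains
damage. If $h^{k+1}(u^+)=\bot$, both terms then vanish. Otherwise each step
\eqref{eq:transport} along an edge $e$ changes $\theta^k$ by at most
$|\zeta_e-I|+Q^{-4}$. These steps contribute at most $CQ^{-2}$ in the mean. By
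\eqref{eq:refresh},
\[
\big|\theta^k(\hat u)-\Psi(u^+)h^{k+1}(u^+)^{-1}\big|
\leq Q^{-4}+|\zeta_{v_*\hat u}-I|+|\psi^k(v_*)-\Psi(u^+)| .
\]
Since $b(v)=\zeta_{v_*v}^{-1}\psi^k(v_*)$, the last term is at most
$2\av_v|\zeta_{v_*v}-I|$. For each deterministic value of $v_*$ these bounds
have $L^2$ norm at most $CQ^{-2}$. Taking the maximum over the $\ell^3=Q^2$
possible roots costs a factor $Q$. This proves \eqref{eq:down}.

Let $o=(z_1,\rho+2)$, a site of level $H$. We have $h^H(o)\neq\bot$ unless one
of the sites $(z_1,t)$, $1\leq t\leq\rho+2$, is damaged. Put
$\alpha=\theta^H(o)$ if this is nonzero, and $\alpha=I$ otherwise. Let $V_H$ be
the later half of the box $[(z_1,\rho+3)]$. Then $\alpha$ is determined before
$V_H$ begins.

All but a fraction $\sum_k40/m_k\leq C/m_0$ of the sites $u\in V_H$ are
interior on every level $k<H$. For such $u$ put $u_0=u$ and $u_{k+1}=u_k^+$. By
induction, $u_k$ has the same cell as the level $k$ site whose box contains
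$u$, and is at most three steps earlier. So $u_{H-1}$ lies more than $2Q+1$
steps after the beginning of period $\rho+3$. Therefore $u_H=o$.

If $G=SO(2)$, write $\chi_k(v)=\exp(\mathrm i\,p_k\cdot v)$ with
$|p_k|\leq CQ_k^{-3}$. The site $u_k$ is within bounded distance of the image
of $u$ under a linear rescaling of norm at most one. Hence
$\prod_{k\leq H}\chi_k(u_k)$ is within $C/m_0$ of $\chi(u)^{-1}$, for a
deterministic homomorphism $\chi$ with $|\chi-I|\leq C/m_0$ on unit vectors.
For the other groups put $\chi=I$.

Now sum \eqref{eq:down} over $k<H$. We have $\theta^0=\chi_0s$ unless
$\theta^0=0$, and the zero matrix is at distance $\sqrt n$ from $G$. It follows
that
\begin{equation}\label{eq:order}
\av_{u\in V_H}\EE|\alpha^{-1}s(u)-\chi(u)|\leq C/m_0\leq\delta
\end{equation}
for large $m_0$, uniformly in $H$ and $K$.

Let $v$ be uniform in $V_H$ and independent of the run, and put
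\[
\xi_H(u)=\chi(v)^{-1}\alpha^{-1}\xi(v+u),
\]
extended arbitrarily to times before the start. Since $K$ commutes with $G$,
this field evolves according to $K$ once $v+u$ is later than the beginning of
$V_H$. All sides of $V_H$ tend to infinity. By compactness we can pass to a
subsequence along which $\chi$ and the law of $\xi_H$ converge.

Because $K$ is weakly continuous, the limit $\xi$ is a realization of the PCA
on all of $\ZZ^3$. The averaging over $v$ makes $\chi(u)^{-1}\xi(u)$
stationary, and \eqref{eq:order} gives $\EE|s(u)-\chi(u)|\leq\delta$. This
proves b), and also a) when $\chi=I$. In a), the matrix $\int s_x\,d\mu$ is
invertible because $\delta<1$, so the measures $g\mu$ are distinct.\qed

\section{The variance estimate \eqref{eq:variance}}\label{sec:variance}

Suppose that $\chi_0,\dots,\chi_{k-1}$ have been chosen. Let $\sigma_k$ be the
supremum of $\|\zeta_e-I\|_2$ over the late level $k$ edges, computed with
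$\chi_k=I$. We prove by induction that
\begin{equation}\label{eq:induction}
\sigma_k\leq\tfrac13Q_k^{-3},
\end{equation}
and choose $\chi_k$ on the way. By \eqref{eq:pi} and the choice of $\epsilon$,
we have $\sigma_0\leq CQ_0^{-4}$. Assume now \eqref{eq:induction} on level $k$.

\subsection*{Centring}
We show that $\chi_k$ can be chosen so that \eqref{eq:variance} holds on level
$k$ and
\begin{equation}\label{eq:skew}
|\EE(\zeta_e-\zeta_e^{\mathsf T})|\leq CQ^{-20}
\qquad\text{for all late edges }e.
\end{equation}

Let $G\neq SO(2)$. The law of the run is $G$-invariant. The action of $G$ fixes
the labels and multiplies all $\psi^k$ on the left, so it conjugates $\zeta_e$.
Thus $\EE(\zeta_e-\zeta_e^{\mathsf T})$ is a skew matrix that commutes with
$G$. It is therefore zero.

Let $G=SO(2)$. Choose a late edge $e_j$ in each of the three directions, and a
rotation $\tau_j$ nearest to $\EE\zeta_{e_j}$. Then $|\tau_j-I|\leq2\sigma_k$.
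Define $\chi_k$ by $\chi_k(u-u^{(j)})=\tau_j$. This multiplies the errors in
direction $j$ by $\tau_j^{-1}$. So \eqref{eq:variance} holds, and
$\EE\zeta_{e_j}$ becomes a multiple of $I$.

Any other late edge $e$ in direction $j$ is a translate of $e_j$. Translate the
initial configuration and the starting time by the corresponding level $0$
vector, but keep the noise. This gives a second run of height $k$. Its error at
$e$ has the law of $\zeta_{e_j}$: the noise is stationary, and a translation
changes each $\chi_i$ by a constant rotation, which does not affect errors.
Form $\F_0$ from the faults after the earlier of the two starting times. By
Lemma~\ref{lem:local}a), the two runs have the same error at $e$ unless an
endpoint of $e$ is in $\F_k$. Now \eqref{eq:skew} follows from
Lemma~\ref{lem:sparse}.

\subsection*{Independence}
For a late edge $e$, keep the noise under the sites within distance $\rho$ of
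its endpoints. Replace all other noise by a fixed value without a fault, and
all initial frames by $I$. Let $I+\Delta_e$ be the error of $e$ in this
modified run. The set $\F_0$ of the original run serves for both runs. So by
Lemma~\ref{lem:local}a), $\zeta_e=I+\Delta_e$ unless an endpoint of $e$ is in
$\F_k$.

For an orthogonal matrix $\zeta$,
\begin{equation}\label{eq:sym}
\zeta+\zeta^{\mathsf T}-2I=-(\zeta-I)^{\mathsf T}(\zeta-I).
\end{equation}
Together with \eqref{eq:variance}, \eqref{eq:skew} and Lemma~\ref{lem:sparse},
this gives
\begin{equation}\label{eq:moments}
|\Delta_e|\leq2\sqrt n,\qquad\|\Delta_e\|_2\leq2Q^{-3},\qquad
|\EE\Delta_e|\leq CQ^{-6}.
\end{equation}
By construction, $\Delta_e$ and $\Delta_{e'}$ are independent when the edges
are at distance greater than $2\rho$.

\subsection*{Linearization}
Let $u'\to u$ be a late edge of level $k+1$. Write $D,\bar b,\Psi$ for the
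objects attached to $u$, and $D',\bar b',\Psi'$ for those attached to $u'$. Put
\[
L=\av_{v'\in D',\,v\in D}\ \sum_{e\in\gamma(v',v)}\Delta_e^{\pm},
\qquad
S=\sum_{\mathcal P}\ \av_{(v',v)\in\mathcal P}
\Big(\sum_{e\in\gamma(v',v)}|\Delta_e|\Big)^2 .
\]
Here $\Delta_e^\pm$ is $\Delta_e$ or its transpose, according to the direction
of traversal. The set $\mathcal P$ runs through $D\times D$, $D'\times D'$ and
$D'\times D$.

Suppose that $N(u)$ contains no damage. This fails with probability at most
$CQ^{-17}$. Then $\zeta_e=I+\Delta_e$ on all these paths, and the input on the
edge $u'\to u$ is $[Y]_{k+1}$, where
\[
Y=\av_{v'\in D',\,v\in D}b(v')^{\mathsf T}\zeta_{v'v}\,b(v).
\]

The summand in \eqref{eq:root} equals
$|\zeta_{v_*v}\zeta_{vv'}-\zeta_{v_*v'}|^2$. Its mean over all three variables
is at most $9S$, so the minimum of \eqref{eq:root} is at most $9S$. As
$|b(v)-b(v')|=|\zeta_{v_*v}-\zeta_{v_*v'}|$ for $v,v'\in D$, we get
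$\av_{D\times D}|b(v)-b(v')|^2\leq16S$.

The point $\Psi$ minimizes $\av_D|b-\Psi|^2$ over $G$, so this mean is at most
$16S$ too. At the minimum, $\Psi^{-1}\bar b$ is symmetric. Averaging
\eqref{eq:sym} for $\zeta=\Psi^{-1}b(v)$ therefore gives $|\bar b-\Psi|\leq8S$.
The same estimates hold on $D'$.

Now write
$Y=\bar b'^{\mathsf T}\bar b+\av b(v')^{\mathsf T}(\zeta_{v'v}-I)b(v)$. In the
second term, replacing $b(v')$ and $b(v)$ by $\Psi'$ and $\Psi$ costs at most
$CS$, by the Cauchy--Schwarz inequality. For orthogonal matrices $\zeta_i$,
telescoping gives
\[
\Big|\prod_i\zeta_i-I-\sum_i(\zeta_i-I)\Big|\leq\Big(\sum_i|\zeta_i-I|\Big)^2 .
\]
Hence $|Y-\Psi'^{-1}\Psi|\leq|L|+CS$. After rounding,
\begin{equation}\label{eq:linear}
\big|\Psi'[Y]_{k+1}\Psi^{-1}-I\big|\leq2|L|+CS+Q_{k+1}^{-4}.
\end{equation}

\subsection*{Averaging}
Let $\varphi_e$ be the mean number of traversals of $e$, summed over the three
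families of paths. A path contains a given unit step only if two specified
coordinates of its endpoints have prescribed values. So
$\varphi_e\leq C\ell^{-2}$. All paths have length at most $CQ$, whence
\begin{equation}\label{eq:energy}
\sum_e\varphi_e\leq CQ,\qquad\sum_e\varphi_e^2\leq CQ/\ell^2=C/m .
\end{equation}
This is where we use that space-time has three dimensions. By
\eqref{eq:moments} and the finite range of dependence,
\[
\|L\|_2\leq CQ^{-3}m^{-1/2}+CQ^{-5}.
\]

Expand the squares in $S$ and write $S=S_1+S_2$, where $S_1$ collects the pairs
of edges at distance at most $2\rho$. Then
$S_1\leq C\sum_e\varphi_e|\Delta_e|^2$. Since $\Delta_e$ is bounded,
$\EE|\Delta_e|^4\leq CQ^{-6}$. So this sum has mean at most $CQ^{-5}$ and
variance at most $CQ^{-6}/m$. Each product in $S_2$ has independent factors,
and so has $L^2$ norm at most $4Q^{-6}$. Thus $\|S_2\|_2\leq CQ^{-4}$.

Inserting these bounds into \eqref{eq:linear}, and adding the contribution of
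the damaged case, we obtain
\[
\sigma_{k+1}\leq CQ_k^{-3}m_k^{-1/2}+CQ_k^{-4}\leq\tfrac13Q_{k+1}^{-3}
\]
for large $m_0$. This completes the induction and the proof of
\eqref{eq:variance}.

\section{Phase transition versus bifurcation}\label{sec:bif}

Three standard arguments put Theorem~\ref{theo:main} in context. Let
$K^p=(1-p)K_*+p\lambda$, $0\leq p\leq1$. The theorem applies for
$p\leq\epsilon$.

On a finite torus, each $K^p$ has a transition density bounded away from zero.
By Doeblin's theorem it has a unique stationary measure, which attracts all
initial distributions exponentially fast. By uniqueness this measure is
$G$-invariant. So no finite system breaks the symmetry.

On $\ZZ^2$, each update ignores the past with probability $p$. The set of sites
on which a given state depends is thus dominated by a branching process with
mean offspring $5(1-p)$. For $p>4/5$ this process dies out, and again there is
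a unique stationary measure, which is attracting and $G$-invariant. So the
family $K^p$ has a phase transition.

\begin{rem}\upshape
Dimension two is the lowest possible. Consider a rule on $\ZZ$ with a positive
$C^2$ density. The law of a realization for all times is a Gibbs measure on
$\ZZ^2$ whose interaction is minus the logarithm of the density, as in
\cite{LMS}. This interaction is smooth, $G$-invariant and of finite range. By
the Mermin--Wagner theorem in the form of \cite{DS,Pf}, every Gibbs measure of
such an interaction is $SO(n)$-invariant.
\end{rem}

\section{Symmetry breaking for coupled map lattices}\label{sec:cml}

\noindent\textbf{Proof of Theorem~\ref{theo:cml}.}
We work in the coordinates $(g,a)$. We first replace $K_*$ by a rule with
finitely many moves, and then generate these moves by expanding interval maps,
following \cite{GM}.

Let $d$ bound the degrees of the polynomials $\pi$. There is a finitely
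supported probability measure $\nu$ on $G$ that agrees with Haar measure on
polynomials of degree at most $6d$, and whose support contains $I$ and
generates a dense subgroup. Indeed, the Haar moment vector lies in the relative
interior of the convex hull of the moment vectors of points. We can therefore
give small positive masses to $I$ and to finitely many topological generators,
and represent the remainder by Carath\'eodory's theorem.

Let $P(a'|g',\cdot)\geq\epsilon/\#A$ be the probability under $K_*$ of the new
label $a'$, given the new frame $g'$ and the old neighbourhood. Define a rule
$K'$ that moves a cell from $(g,a)$ to $(g\tau,a')$ with probability
\begin{equation}\label{eq:branches}
\nu(\tau)\,P(a'|g\tau,\cdot).
\end{equation}
We claim that, on every lattice, each stationary measure $\mu$ of $K_*$ is
stationary for $K'$.

Fix a configuration at time $-1$. Apply $K_*$, and then $K_*$ or $K'$, and
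consider a local function of the result. Let $g^0,g^1$ be the frames at times
$0$ and $1$. Given these frames, the expectation of the function is a
polynomial of degree at most $6d$ in each $g_x^0$. This is because $g_x^0$
enters three observations at time $0$ and three at time $1$.

Under $K_*$, the frames $g^0,g^1$ are independent and Haar distributed. Under
$K'$, the frames $g^1$ are Haar distributed, and $g^0_x=g^1_x\tau_x^{-1}$ with
$\tau_x\sim\nu$ independent of each other and of $g^1$. By the choice of $\nu$
the two expectations are equal. Hence $\mu K'=\mu K_*K'=\mu K_*K_*=\mu$.

Now give each cell an additional coordinate $z_x\in[0,1)$. Divide $[0,1)$ into
consecutive intervals indexed by $(\tau,a')$, in a fixed order, with the
lengths \eqref{eq:branches}. The map $\T$ performs the move whose interval
contains $z_x$, and maps that interval affinely onto $[0,1)$. The lengths are
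$G$-invariant polynomials bounded away from $0$ and $1$, so $\T$ has the stated
form. It sends $\Leb^\Lambda\otimes\mu'$ to $\Leb^\Lambda\otimes\mu'K'$ for
every $\mu'$.

It follows that the measures in ii) are invariant. The measure
$g\mu=(g\mu)K_*$ is a mixture of product measures whose one-cell densities are
uniformly bounded above and below. This gives the bounds on the conditional
densities.

For i), let $\mu_\Lambda$ be the stationary measure of $K_*$ on the torus. Then
$\Leb^\Lambda\otimes\mu_\Lambda$ is invariant under $\T$ and $G$, and it is
equivalent to $(\Leb\otimes\lambda)^\Lambda$.

Let $\phi$ be continuous on $M^\Lambda$. Under $K'$ the frames move
autonomously, and in each step all labels are resampled with probability
$\epsilon^{\#\Lambda}$. So $K'^{\,j}\phi$ is within
$2\|\phi\|_\infty(1-\epsilon^{\#\Lambda})^j$ of a continuous function of the
frames alone. The frames perform a random walk on $G^\Lambda$ whose steps
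include the identity and generate a dense subgroup. By the It\^o--Kawada
theorem \cite{KI}, its law converges weakly to Haar measure. Thus
$K'^{\,j}\phi$ converges uniformly to a constant, and the stationary $K'$-chain
is mixing.

By uniform expansion, $z$ is determined by the initial state and the sequence
of moves. So $(\T,\Leb^\Lambda\otimes\mu_\Lambda)$ is isomorphic to the shift
on the paths of this chain, and it is mixing as well. Being ergodic and
equivalent to the reference measure, it is the only absolutely continuous
invariant probability measure.\qed

\end{document}
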